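\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\frake}{\mathfrak e}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{\operatorname{GL}}
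\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ur}{\mathrm{ur}}

\begin{document}

\title[Borcherds products and the effective Shafarevich conjecture]
{Borcherds products and the effective Shafarevich conjecture for some
trigonal curves and K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the effective Shafarevich conjecture, over every number field, for
the trigonal curves of genus $7$ whose canonical class is four times the
trigonal pencil, and for the curves of genus $6$ having a point with
Weierstrass semigroup $\langle 3,7\rangle$. We also prove an effective
Shafarevich theorem for four families of elliptic K3 surfaces, of dimensions
$10$ to $13$. The proofs rest on a unit equation satisfied by Borcherds
products for a lattice of signature $(14,2)$.
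\end{abstract}

\maketitle

\section{Introduction}

Faltings proved that over a number field $K$ only finitely many curves of a
given genus $g\geq 2$ have good reduction outside a given finite set $S$ of
primes \cite{Fa}. His proof does not bound their heights. The \emph{effective
Shafarevich conjecture} asserts that the stable Faltings height $h_F(C)$ of the
Jacobian of such a curve is bounded by a computable function of $K$, $S$ and
$g$. It implies an effective form of the Mordell conjecture \cite{Re}. The
analogous finiteness theorems for K3 surfaces, due to Andr\'e \cite{An} and She
\cite{Sh}, depend on Faltings' work and are ineffective too.

Building on the work of Coates on elliptic curves \cite{Co}, von K\"anel proved
the conjecture for hyperelliptic curves \cite{vK1}, and de Jong and R\'emond
proved it for cyclic covers of $\P^1$ of prime degree \cite{dJR}. Javanpeykar
treated del Pezzo surfaces, and plane quartics whose reductions outside $S$ are
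again smooth plane quartics \cite{Ja}. In these cases there is a configuration
of points which stays in general position modulo every good prime. Its cross
ratios solve the $S$-unit equation, and Baker's method applies. A second
approach uses modularity. It gives height bounds for abelian varieties of
$\GL_2$-type over certain totally real fields, see \cite{vK2}, \cite{Al}.

For triple covers of $\P^1$ which are not Galois, the branch points are of no
use in the first approach. Two of them may collide modulo a prime while the
curve remains smooth. In this paper we find other solutions of the unit
equation for two families of such covers. They are values of Borcherds products
at the period point of a K3 surface attached to the curve.

To state the results, we write $D_K$ for the absolute value of the discriminant
of $K$, and $N_S$ for the product of the norms of the primes in $S$. The letter
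$\kappa$ always denotes an effectively computable number which depends only on
$[K:\Q]$.

\begin{theorem}
\label{intro:curves}
(See Section \ref{sect:curves}.) Let $C$ be a smooth projective curve over $K$
with good reduction outside $S$. Assume that over $\bar K$ one of the following
holds:
\begin{enumerate}
\item[(i)] $C$ has genus $7$, and there is a map $f:C\to\P^1$ of degree $3$
with $\omega_C\cong f^*\calO(4)$.
\item[(ii)] $C$ has genus $6$ and has a point whose Weierstrass semigroup is
generated by $3$ and $7$.
\end{enumerate}
Then $h_F(C)\leq (2D_KN_S)^{\kappa}$.
\end{theorem}

These curves have equations
\[
y^3+a(x)y+b(x)=0,
\]
with $\deg a\leq 6$, $\deg b\leq 9$ in case (i), and $\deg a\leq 4$, $\deg b=7$
in case (ii). They depend on $13$ and $10$ moduli, respectively. Hence the
general one is not a cyclic cover of the line. Good reduction refers to the
abstract curve, and nothing is assumed about the shape of the reduced curve or
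about the Jacobian. As far as we know, no effective bound was available for
either family, even over $\Q$.

Next, let $X$ be an elliptic K3 surface with a section which has exactly one
reducible geometric fibre, of Kodaira type $I_1^*$, $IV^*$, $III^*$ or $II^*$.
These four families have dimensions $13$, $12$, $11$ and $10$. We say that $X$
has good reduction at a prime $\frakp\nmid 6$ if, over the completed maximal
unramified extension of $K_\frakp$, it has a Weierstrass equation whose
reduction is a surface of the same kind. In Section \ref{sect:K3} we attach to
$X$ a tuple $J(X)$ of invariants in $K$, which determines $X$ over $\bar K$ up
to at most $18$ possibilities. We write $h$ for the absolute logarithmic Weil
height.

\begin{theorem}
\label{intro:K3}
(See Section \ref{sect:K3}.) If $X$ is such a surface over $K$ with good
reduction at all $\frakp\notin S$, $\frakp\nmid 6$, then
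$h(J(X))\leq (2D_KN_S)^{\kappa}$.
\end{theorem}

Let us outline the proof. A quadratic twist of the double cover
$w^2=y^3+ay+b$ is a K3 surface. Its period lies in the hermitian domain $\D$ of
a lattice $T$ of signature $(14,2)$. If the curve is smooth, the period avoids
the mirrors of all roots of $T$. The vector valued form obtained from
$\eta^{-12}$ has a Borcherds lift $\lambda$ of weight $0$ whose zeros and poles
lie on such mirrors. We show that, after a normalization, $1-\lambda$ is a
Borcherds product of the same kind (Theorem \ref{thm:pencil}). There is one
such function for every flag of a certain type in a quadratic space of
dimension $14$ over $\F_2$. Related identities occur in the work of Allcock and
Freitag, who express Cayley's cross ratios of a cubic surface by Borcherds
products \cite{AF}, and in the work of Kond\=o on Enriques surfaces \cite{Ko}.

In Section \ref{sect:families} we prove that the values of these functions do
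not depend on the twist. In Section \ref{sect:degen} we prove that one of them
tends to $0$ or $\infty$ in every degeneration, so that they determine the
curve up to finitely many possibilities. This uses two lemmas on roots from
Section \ref{sect:lattices}. The height bounds then follow from the theory of
linear forms in logarithms (Section \ref{sect:heights}). Finally, the parity of
a theta characteristic shows that the curves of Theorem \ref{intro:curves}
cannot have hyperelliptic reduction at a prime not dividing $6$. This is why
good reduction of the abstract curve suffices.

We do not prove the effective Shafarevich conjecture for all curves of genus
$6$ or $7$. Our families contain no complete curves, and we obtain no case of
the effective Mordell conjecture. We have not computed a numerical value for
$\kappa$.

\section{Lattices and roots}
\label{sect:lattices}

For an even lattice $M$ we put $Q(x)=\frac12(x,x)$ and write $M'$ for the dual
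lattice. A \emph{root} is a vector $r\in M$ with $(r,r)=2$. Root lattices are
positive definite, $U$ is the hyperbolic plane, and $M(2)$ is $M$ with its form
multiplied by $2$.

We say that $M$ is \emph{of type D} if it has signature $(14,2)$, if
$M'/M\cong(\Z/2\Z)^2$, and if $Q\equiv\frac12\pmod\Z$ on the three non-zero
classes. Two distinct non-zero classes then have product $\frac12$ modulo $\Z$.
By \cite{Ni}, Corollary 1.13.3, every lattice of type D is isometric to
\[
U^2\oplus E_8\oplus D_4\cong U^2\oplus D_{12}.
\]

\subsection{Flags}

Let $T$ be a lattice of type D. The form $Q$ induces a quadratic form $q$ on
the $\F_2$-vector space
\[
V=T/2T'.
\]
We write $\bar x$ for the class of $x\in T$. The space $V$ is the orthogonal
sum of six hyperbolic planes and the anisotropic plane $D_4/2D_4'$. So it is
non-degenerate of dimension $14$ and Witt index $6$, and it has
$2^{13}+2^6=8256$ non-singular vectors. The class of a root is non-singular.

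Let $R\subset V$ be a maximal totally singular subspace. Then $R^\perp/R$ is an
anisotropic plane. The non-singular vectors of $R^\perp$ therefore form three
cosets of $R$, with $64$ elements each. Two such vectors are orthogonal if and
only if they lie in the same coset.

\begin{definition}
A \emph{flag} $\varrho=(R,\alpha,\beta,\gamma)$ consists of a maximal totally
singular subspace $R\subset V$ and an ordering $\alpha,\beta,\gamma$ of the
non-zero cosets of $R$ in $R^\perp$. We say that $\varrho$, or $R$,
\emph{avoids} a set $\Phi_0$ of roots if $\bar r\notin R^\perp$ for all
$r\in\Phi_0$.
\end{definition}

\begin{lemma}
\label{lem:MR}
Let $M_R$ be the inverse image of $R$ in $T$, with the quadratic form $Q/2$.
Then $M_R$ is of type D, and $M_R'$ is the inverse image of $R^\perp$ in $T$.
The vectors of $M_R'$ on which $Q/2$ has the value $\frac12$ are the roots $r$
of $T$ with $\bar r\in R^\perp$.
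\end{lemma}

\begin{proof}
The lattice $M_R$ is even because $q$ vanishes on $R$. Its dual consists of the
$x\in T\otimes\Q$ with $(x,M_R)\subset 2\Z$. Since $M_R\supset 2T'$, this means
that $x\in T$ and $\bar x\in R^\perp$. Hence $M_R'/M_R=R^\perp/R$, and the
remaining statements follow.
\end{proof}

\subsection{Two lemmas on roots}

The first lemma will be applied at interior points of the period domain, the
second at its boundary.

\begin{lemma}
\label{lem:interior}
Let $\Phi\subset T$ be a finite root system such that $\Phi/\pm1$ injects into
$V$. Let $\Phi_0\subsetneq\Phi$ be empty or a subsystem of type $A_1$ or $A_2$.
Let $m:V\to\Z_{\geq0}$ be a function whose support is the image of
$\Phi\setminus\Phi_0$. Then there is a flag $(R,\alpha,\beta,\gamma)$ avoiding
$\Phi_0$ such that
\[
\sum_{v\in\alpha}m(v)\neq\sum_{v\in\beta}m(v).
\]
\end{lemma}

\begin{proof}
We choose $R$ uniformly at random. By Witt's theorem, the orthogonal group of
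$V$ is transitive on the non-singular vectors, and on the pairs of distinct
non-singular vectors with a given product. In particular, the probability $p$
that a non-singular vector $v$ lies in $R^\perp$ does not depend on $v$.

Half of the vectors of $v^\perp$ are non-singular, because translation by $v$
changes the value of $q$ there. So among the non-singular $v'\neq v$ there are
$4095$ with $(v,v')=0$ and $4160$ with $(v,v')=1$. If $v\in R^\perp$, then $63$
of the former and $128$ of the latter lie in $R^\perp$. Hence the probability
that both $v$ and $v'$ lie in $R^\perp$ is
\begin{equation}
\label{eq:prob}
\frac{p}{65}\quad\text{if $(v,v')=0$},\qquad\qquad
\frac{2p}{65}\quad\text{if $(v,v')=1$}.
\end{equation}

Write $m_\alpha,m_\beta,m_\gamma$ for the sums of $m$ over the three cosets, and
put
\begin{align*}
F(R)&=\tfrac12\big((m_\alpha-m_\beta)^2+(m_\beta-m_\gamma)^2
+(m_\gamma-m_\alpha)^2\big)\\
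&=\sum_{\substack{v,v'\in R^\perp\\(v,v')=0}}m(v)m(v')
-\frac12\sum_{\substack{v,v'\in R^\perp\\(v,v')=1}}m(v)m(v').
\end{align*}
Let $F^*(R)$ be $F(R)$ if $R$ avoids $\Phi_0$, and $0$ otherwise. The image of
$\Phi_0$ has at most three elements. So by \eqref{eq:prob}, for $v$ in the
support of $m$, the probability that $v\in R^\perp$ and that $R$ avoids
$\Phi_0$ is at least $59p/65$. We keep only the diagonal terms in the first
sum, and we drop the condition that $R$ avoids $\Phi_0$ in the second. The mean
value of $F^*$ is then seen to be at least
\begin{equation}
\label{eq:mean}
\frac{p}{65}\Big(59\sum_v m(v)^2-\sum_{(v,v')=1}m(v)m(v')\Big).
\end{equation}

In an irreducible simply laced root system with Coxeter number $\mathsf h$,
every root has product $1$ with exactly $2\mathsf h-4$ roots. As $\Phi$ has
rank at most $14$, its components have $\mathsf h\leq30$. So every $v$ in the
support of $m$ has product $1$ with at most $56$ vectors in the support. The
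second sum in \eqref{eq:mean} is therefore at most $56\sum_v m(v)^2$, and
\eqref{eq:mean} is positive. Thus $F^*(R)>0$ for some $R$, and a suitable
ordering of the cosets gives the flag.
\end{proof}

\begin{lemma}
\label{lem:cusp}
Let $I\subset T$ be a primitive isotropic sublattice of rank $2$. Let
$\Phi_0\subset I^\perp$ be empty or a root system of type $A_1$ or $A_2$. Then
there is a flag $(R,\alpha,\beta,\gamma)$ avoiding $\Phi_0$ such that $I^\perp$
contains a root with class in $\alpha$, and no root with class in $\beta$.
\end{lemma}

\begin{proof}
Every isotropic vector of $T'$ lies in $T$. So $I$ is primitive in $T'$, and
$T\to\Hom(I,\Z)$ is surjective. Hence
\[
T=\langle e_1,f_1\rangle\oplus\langle e_2,f_2\rangle\oplus E,
\qquad I=\Z e_1+\Z e_2,
\]
where $e_i,f_i$ are hyperbolic pairs and $E$ is positive definite of rank $12$.
Adjoining a non-zero class of $E'/E$ gives an odd unimodular lattice with even
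sublattice $E$. The unimodular lattices of rank $12$ are $\Z^{12}$,
$\Z^4\oplus E_8$ and $D_{12}^+$, see \cite{CS}, Chapter 16. So $E$ is $D_{12}$
or $D_4\oplus E_8$.

We may assume that no root of $\Phi_0$ lies in $2I\oplus E$. Indeed, let
$\phi:\Z\Phi_0\to I$ be the projection along $E$. Eichler transvections of $T$
act on $I^\perp$ by
\[
x\longmapsto x+(x,\mu_1)e_1+(x,\mu_2)e_2,\qquad \mu_1,\mu_2\in E.
\]
The map $E\to\Hom(\Z\Phi_0,\F_2)$ is surjective. For $A_2$ this holds because
its determinant is odd, and for $A_1$ because every root of $E$ has product $1$
with some other root. So we can change the decomposition by a transvection in
such a way that $\phi$ becomes injective modulo $2$.

Both possible lattices $E$ contain $D_4\oplus D_8$. Hence they contain twelve
orthogonal roots $r_1,\dots,r_{12}$ together with their half sum, namely the
roots $\epsilon_{2i-1}\pm\epsilon_{2i}$ in the usual coordinates. These thirteen
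vectors span a lattice $E_0\cong D_{12}'(2)$, whose only roots are the
$\pm r_i$. Put
\[
L=\langle 2e_1,f_1\rangle\oplus\langle 2e_2,f_2\rangle\oplus E_0\subset T.
\]
Then $L\cong M'(2)$ with $M=U^2\oplus D_{12}$, and $2L'$ corresponds to $M(2)$.
So $2L'$ has index $4$ in $L$, and $Q$ is even on $2L'$. Moreover
$2T'\subset 2L'$. Consequently $R=2L'/2T'$ is totally singular,
$R^\perp=L/2T'$, and $R$ has dimension $6$.

The roots of $I^\perp$ with class in $R^\perp$ are the roots of
$2I\oplus E_0$, that is, the elements of $\pm r_i+2I$. None of them lies in
$\Phi_0$. Their mutual products are even, so their classes lie in a single
coset of $R$. We call this coset $\alpha$.
\end{proof}

\section{A pencil of Borcherds products}
\label{sect:pencil}

Let $M$ be a lattice of type D, and let
\[
\D=\{z\in\P(M\otimes\C);\;(z,z)=0,\ (z,\bar z)<0\}.
\]
This domain has two components. For a vector $r$ of positive norm we write
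$H_r\subset\D$ for the \emph{mirror} $(z,r)=0$. Let $\Gamma(M)$ be the group of
isometries of $M$ which preserve each component and act trivially on $M'/M$.
By the Koecher principle, a $\Gamma(M)$-invariant holomorphic function is
constant on each component. For a non-zero class $\alpha\in M'/M$ we put
\[
Z_\alpha=\sum_{\substack{r\in\alpha/\pm1\\Q(r)=1/2}}H_r .
\]

\begin{theorem}
\label{thm:pencil}
Let $\alpha,\beta,\gamma$ be the non-zero classes of $M'/M$. There is a unique
$\Gamma(M)$-invariant meromorphic function $\lambda$ on $\D$ with
\[
\dv(\lambda)=Z_\alpha-Z_\beta,\qquad \dv(1-\lambda)=Z_\gamma-Z_\beta .
\]
\end{theorem}

\begin{proof}
We work on one component of $\D$. Uniqueness follows from the Koecher
principle. The two standard generators of $\SL_2(\Z)$ act in the Weil
representation $\C[M'/M]$ by
\[
\frake_\mu\mapsto(-1)^{2Q(\mu)}\frake_\mu,\qquad
\frake_\mu\mapsto-\frac12\sum_\nu(-1)^{2(\mu,\nu)}\frake_\nu .
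\]
Both multiply $\frake_\alpha-\frake_\beta$ by $-1$. Since
$\eta^{12}(\tau+1)=-\eta^{12}(\tau)$ and
$\eta^{12}(-1/\tau)=-\tau^6\eta^{12}(\tau)$, the function
\[
\eta(\tau)^{-12}(\frake_\alpha-\frake_\beta)
=\big(e^{-\pi i\tau}+12e^{\pi i\tau}+\cdots\big)(\frake_\alpha-\frake_\beta)
\]
is a weakly holomorphic modular form of weight $-6=1-14/2$ for this
representation. Its constant term vanishes. By \cite{Bo}, Theorem 13.3, there
is a meromorphic function $\Psi_{\alpha\beta}$ with divisor $Z_\alpha-Z_\beta$
which transforms under $\Gamma(M)$ with a character.

As $M$ contains $U^2\oplus E_8$, the only non-trivial character of $\Gamma(M)$
is the determinant (\cite{GHS}, Theorem 1.7). The reflection in a root of $M$
belongs to $\Gamma(M)$ and has determinant $-1$. It fixes pointwise a mirror
along which $\Psi_{\alpha\beta}$ has neither a zero nor a pole. Hence the
character is trivial.

Let $r\in\gamma$ with $Q(r)=\frac12$. The reflection $\sigma(x)=x-2(x,r)r$
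preserves $M$ and each component of $\D$, and it interchanges $\alpha$ and
$\beta$. Therefore $\Psi_{\alpha\beta}\cdot\sigma^*\Psi_{\alpha\beta}$ is
$\Gamma(M)$-invariant and has trivial divisor, so it is a non-zero constant.
Since $\sigma$ fixes $H_r$ pointwise, $\Psi_{\alpha\beta}$ is a non-zero
constant on $H_r$. By the Eichler criterion (\cite{GHS}, Proposition 3.3),
$\Gamma(M)$ permutes the vectors $r$ under consideration transitively. So a
constant multiple $\lambda$ of $\Psi_{\alpha\beta}$ is equal to $1$ on all of
$Z_\gamma$. Now $(1-\lambda)/\Psi_{\gamma\beta}$ is $\Gamma(M)$-invariant and
has no poles. It is therefore constant, and it is not zero.
\end{proof}

The lattices $T$ and $M_R$ have the same domain $\D$. Applying the theorem to
$M_R$ and using Lemma \ref{lem:MR}, we obtain:

\begin{corollary}
\label{cor:lambda}
For every flag $\varrho=(R,\alpha,\beta,\gamma)$ there is a meromorphic
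function $\lambda_\varrho$ on $\D$ such that
\[
\dv(\lambda_\varrho)=\sum_{\bar r\in\alpha}H_r-\sum_{\bar r\in\beta}H_r,\qquad
\dv(1-\lambda_\varrho)=\sum_{\bar r\in\gamma}H_r-\sum_{\bar r\in\beta}H_r,
\]
where $r$ runs through the roots of $T$ up to sign. For every isometry $g$ of
$T$ we have $\lambda_{g\varrho}(gz)=\lambda_\varrho(z)$.
\end{corollary}

\begin{lemma}
\label{lem:boundary}
Let $I$ and $\varrho$ be as in Lemma \ref{lem:cusp}. On the Baily--Borel
compactification of $\Gamma(M_R)\bs\D$, the function $\lambda_\varrho$ is
regular and vanishes at every point of the open boundary curves attached
to $I$.
\end{lemma}

\begin{proof}
The compactification is normal and its boundary has codimension greater than
$1$, so $\lambda_\varrho$ extends meromorphically. The boundary of the image of
$H_r$ consists of the boundary components attached to the isotropic subspaces
of $r^\perp$. Hence the curves attached to $I$ are disjoint from the closure of
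the polar divisor, and they are contained in the closure of the divisor of
zeros. The assertion follows by normality.
\end{proof}

\section{Trigonal curves and elliptic K3 surfaces}
\label{sect:families}

\subsection{Three families of curves}

Let $c=(a,b)$ be a pair of binary forms of degrees $6$ and $9$ over a field in
which $6\neq0$. Put $\Delta=4a^3+27b^2$, and let $C_c$ be the curve
\[
y^3+ay+b=0
\]
in the total space of $\calO_{\P^1}(3)$. Its arithmetic genus is $7$.

\begin{definition}
The pair $c$ is of \emph{type $0$} if $C_c$ is smooth. Suppose that $C_c$ has
exactly one geometric singular point, lying over $\xi\in\P^1$. Then $c$ is of
\emph{type $1$} if $\ord_\xi a=1$ and $\ord_\xi b\geq2$, and of \emph{type $2$}
if $\ord_\xi a\geq2$ and $\ord_\xi b=2$.
\end{definition}

For $k=1,2$ the singularity of a curve of type $k$ is of type $A_k$. We write
$\calW_k$ for the set of pairs of type $k$ in characteristic $0$. The group
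$\GL_2$ acts on it by substitution.

\begin{lemma}
\label{lem:J}
The set $\calW_k$ is a smooth, geometrically irreducible, locally closed
subvariety of $\A^{17}_\Q$. There is a morphism $J$ from $\calW_k$ to an affine
space over $\Q$ whose non-empty geometric fibres are the $\GL_2$-orbits.
\end{lemma}

\begin{proof}
The variety $\calW_0$ is the complement of the discriminant hypersurface, so it
is affine. All stabilizers are finite, because a curve of genus $7$ has
finitely many automorphisms. So all orbits are closed, and generators of the
ring of invariants define $J$.

For $k=1,2$ the point $\xi$ is a simple zero of $a$, respectively of the
derivative of $b$, and so it depends regularly on $c$. We move it to $\infty$
and make $a$, respectively $b$, a monic polynomial in $x$ whose second
coefficient vanishes. Then $G=y^3+ay+b$ is equal to $y^3+x^5y$, respectively
$y^3+x^7$, plus terms of lower weight. The remaining freedom is an action of
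$\mathbb G_m$ with positive weights on the coefficients. The Jacobian algebra
of $G$ is finite and free over the ring of coefficients. The determinant
$\delta$ of multiplication by $G$ on it is homogeneous of positive weight, and
$c$ is of type $k$ exactly when $\delta\neq0$. This gives the first assertion.
For $J$ we take generators of the ring of functions of weight $0$ on
$\{\delta\neq0\}$.
\end{proof}

\subsection{Periods}
\label{sect:periods}

We now work over $\C$. For standard facts on elliptic K3 surfaces we refer to
\cite{Hu}, Chapter 11. Let $\ell\neq 0$ be a linear form with zero
$\xi\in\P^1$, and consider the Weierstrass equation
\begin{equation}
\label{eq:weier}
w^2=y^3+\ell^2a\,y+\ell^3b .
\end{equation}
We call $(c,\ell)$ \emph{regular} if $\Delta\neq0$ and \eqref{eq:weier} is
minimal at every point of $\P^1$. The Weierstrass surface then has only
rational double points, and its minimal resolution $X$ is a K3 surface. Away
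from $\xi$, the singular points of the Weierstrass surface correspond to those
of $C_c$ and have the same ADE types.

We give $H^2(X,\Z)$ the negative of the intersection form. The fibre and the
zero section span a copy of $U$. We shall use two facts.
\begin{enumerate}
\item[(A)] The roots of $H^2(X,\Z)$ orthogonal to $U$ and to $H^{2,0}(X)$ form
the disjoint union of the root systems of the reducible fibres.
\item[(B)] A family of regular pairs $(c,\ell)$ over a disc has a simultaneous
resolution after a finite base change \cite{Ar}. So $H^2$ becomes constant, and
the period is holomorphic on the whole disc.
\end{enumerate}

If $c\in\calW_k$, then $(c,\ell)$ is regular for all $\ell$, and the fibre at
$\xi$ is given by the following table. The last column lists the roots of its
root lattice $P$ which are orthogonal to a sublattice $D_4$. In each case all
such sublattices are conjugate under the Weyl group.
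\begin{equation}
\label{eq:table}
\begin{array}{c|c|c|c|c}
\ord_\xi(a,b,\Delta)&\text{$C_c$ over $\xi$}&\text{fibre}&P&D_4^\perp\\ \hline
(*,*,0)&\text{smooth}&I_0^*&D_4&\emptyset\\
(0,0,1)&\text{smooth}&I_1^*&D_5&\emptyset\\
(\geq1,1,2)&\text{smooth}&IV^*&E_6&\emptyset\\
(1,\geq2,3)&A_1&III^*&E_7&3A_1\\
(\geq2,2,4)&A_2&II^*&E_8&D_4
\end{array}
\end{equation}

Let $(c,\ell)$ be regular with $\ell\nmid\Delta$. The fibre at $\xi$ is of type
$I_0^*$, and we obtain a sublattice $U\oplus D_4\subset H^2(X,\Z)$. It is
primitive, since it has no proper even overlattice. Its orthogonal complement
$T$ is therefore of type D, and $H^{2,0}(X)$ is a point $z\in\D$. Let $\Phi$ be
the set of roots of $T$ orthogonal to $z$.

\begin{lemma}
\label{lem:inj}
The set $\Phi$ is the root system of the singularities of $C_c$, and
$\Phi/\pm1$ injects into $V$.
\end{lemma}

\begin{proof}
The first statement follows from (A). Suppose that $r,r'\in\Phi$ have the same
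class and that $r\neq\pm r'$. Then $(r,r')$ is even, hence zero, and
$x=(r-r')/2$ is a vector of norm $1$ in $T'$. As $H^2(X,\Z)$ is unimodular,
there is a non-zero class in $D_4'/D_4$ whose elements $x'$ satisfy
$x+x'\in H^2(X,\Z)$. We can take $x'$ of norm $1$. Then $x+x'$ is a root
orthogonal to $U$ and $z$ which lies neither in $D_4$ nor in $\Phi$. This
contradicts (A).
\end{proof}

\subsection{The unit equation on the parameter space}

Let $\calU_k$ be the variety of pairs $(c,\ell)$ with $c\in\calW_k$,
$\ell\neq0$ and $\ell\nmid\Delta$. The types of the rational double points are
constant on $\calU_k$, so the surfaces $X$ form a smooth family. The lattices
$T$ form a local system. It contains a locally constant root system $\Phi_0$,
which is empty for $k=0$ and of type $A_k$ for $k=1,2$.

Let $Y\to\calU_k$ be the finite covering space whose fibre over $(c,\ell)$ is
the set of flags avoiding $\Phi_0$. By Corollary \ref{cor:lambda} and Lemma
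\ref{lem:inj}, the formula $\lambda(c,\ell,\varrho)=\lambda_\varrho(z)$ defines
a holomorphic map
\[
\lambda:Y\longrightarrow\P^1\setminus\{0,1,\infty\}.
\]
The cover $Y$ is algebraic by the Riemann existence theorem, and $\lambda$ is
algebraic by Borel's extension theorem \cite{Bl}. The action of $\GL_2$ on
$\calU_k$ lifts to $Y$. It preserves $\lambda$ and each connected component.

\emph{From now on we discard the components of $Y$ on which $\lambda$ is
constant.}

\begin{lemma}
\label{lem:descent}
The cover $Y\to\calU_k$ and the function $\lambda$ are defined over a number
field.
\end{lemma}

\begin{proof}
A finite \'etale cover of $\calU_{k,\C}$ is defined over $\bar\Q$. On a
connected smooth variety over $\bar\Q$, every unit defined over $\C$ is a
constant multiple of a unit defined over $\bar\Q$. So on a component of $Y$ we
have $\lambda=t_1u_1$ and $1-\lambda=t_2u_2$, with $t_i\in\C^\times$ and with
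$u_i$ defined over $\bar\Q$. Since $u_1$ is not constant, the relation
$t_1u_1+t_2u_2=1$ determines $t_1$ and $t_2$. Hence they are algebraic.
\end{proof}

\begin{proposition}
\label{prop:indep}
The polynomial
\[
P_c(t)=\prod_{y\in Y_{(c,\ell)}}\big(t-\lambda(y)\big)
\]
does not depend on $\ell$. It depends only on $J(c)$.
\end{proposition}

\begin{proof}
The second statement follows from the first by $\GL_2$-invariance. For the
first, we fix $c$ and show that $\lambda$ is locally constant in $\ell$. It
suffices to let $\ell$ move on an affine line which does not contain $0$. The
inverse image of this line in $Y$ is a smooth curve. We claim that $\lambda$
has a finite limit at each of its punctures, and is therefore locally constant.

Rescaling $\ell$ does not change the surface. So we may assume that $\ell$
tends to a non-zero linear form, with zero $\xi$. By (B), the period tends to a
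point $z_0\in\D$. Let $\Phi_1\supset\Phi_0$ be the set of roots of $T$
orthogonal to $z_0$. In view of Corollary \ref{cor:lambda}, it is enough to
show that $\Phi_1$ and $\Phi_0$ have the same image in $V$.

The lattice $D_4$ specializes into the root lattice $P$ of the fibre at $\xi$.
By (A) and \eqref{eq:table}, we have $\Phi_1=\Phi_0$ unless $C_c$ is singular
over $\xi$. In that case $\Phi_1$ consists of the roots of $P$ orthogonal to
$D_4$. Note that the orthogonal projection of $P$ to the span of $\Phi_1$ lies
in $T'$, because it is the projection of $P\subset H^2(X,\Z)$ to $T\otimes\Q$.

If $k=1$, then $P=E_7$ and $\Phi_1=\{\pm r_1,\pm r_2,\pm r_3\}$. The projection
of $E_7$ contains the vectors $(r_i+r_j)/2$. So all roots of $\Phi_1$ have the
same class in $V$. If $k=2$, then $P=E_8$, the set $\Phi_1$ spans a second copy
of $D_4$, and the projection of $E_8$ is the dual of this copy. So the image of
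$\Phi_1$ has at most $|D_4/2D_4'|-1=3$ elements. The image of $\Phi_0$ already
has three.
\end{proof}

\section{Degenerations}
\label{sect:degen}

\begin{theorem}
\label{thm:finite}
For every polynomial $P\in\C[t]$, the map $J$ takes only finitely many values
on the set of $c\in\calW_k(\C)$ with $P_c=P$.
\end{theorem}

We shall use semistable limits, as in Miranda's treatment of Weierstrass
fibrations \cite{Mi}. One of these limits is a non-reduced curve, and we deal
with it first.

\begin{lemma}
\label{lem:typeII}
Let $c(s)$ be a holomorphic family of pairs over a disc, with
$(c(s),\ell)\in\calU_k$ for $s\neq0$. Assume that $c(0)=(-3f^2,2f^3)$, where
the quartic $\ell f$ has four distinct zeros, and that the monodromy on $T$ is
unipotent, with logarithm $N$. Then $N\neq0$ and $N^2=0$.
\end{lemma}

\begin{proof}
For $A,B\in\C$ we put
\[
\mathfrak a(A,B)=\int_\C|y^3+Ay+B|^{-1}\,|dy\wedge d\bar y|,\qquad
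\mu=\max(|A|^{1/2},|B|^{1/3}).
\]
We have
\begin{equation}
\label{eq:area}
\mathfrak a(A,B)\ll\mu^{-1}\Big(1+\log^+\frac{\mu^6}{|4A^3+27B^2|}\Big).
\end{equation}
Indeed, by rescaling $y$ we may assume that $\mu=1$. The three roots of the
cubic are then bounded and cannot all be close to each other. If $\epsilon$ is
the least distance between two of them, the integral is
$O(1+\log^+\epsilon^{-1})$ and the discriminant has size $\epsilon^2$.

Let $A_s,B_s$ be the coefficients of \eqref{eq:weier} for $(c(s),\ell)$, and
let $\omega_s=dx\wedge dy/w$. Up to a constant factor, the squared Hodge norm
$\|\omega_s\|^2$ is the integral of $\mathfrak a(A_s(x),B_s(x))$ over the two
unit discs which cover $\P^1$. The zeros of $A_0=-3(\ell f)^2$ are double, so
$|A_s|^{-1/2}$ stays bounded in $L^{3/2}$ as $s\to0$. The discriminant
$4A_s^3+27B_s^2$ is a power of $s$ times a form with non-zero limit, so the
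logarithm of its absolute value has $L^3$-norm $O(\log|s|^{-1})$. By
\eqref{eq:area} and H\"older's inequality,
\[
\|\omega_s\|^2=O(\log|s|^{-1}).
\]
On the other hand $\mathfrak a(A_0(x),B_0(x))=\infty$ for all $x$. So
$\|\omega_s\|\to\infty$ by Fatou's lemma.

Let $\nu\in\{0,1,2\}$ be maximal with $N^\nu\neq0$. By Schmid's norm estimate
(\cite{Sc}, Theorem 6.6), a generator of the canonical extension of $H^{2,0}$
has squared norm of exact order $(\log|s|^{-1})^\nu$. The quotient of
$\omega_s$ by this generator is a holomorphic function on the punctured disc.
It and its inverse grow at most like a power of $\log|s|^{-1}$, so it extends
to a unit on the disc. Hence $\|\omega_s\|^2$ has exact order
$(\log|s|^{-1})^\nu$, and $\nu=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
If the theorem fails, there is an algebraic curve in $\calW_k$ on which $P_c$
is constant and $J$ is not. At one of its punctures $J$ has a pole. This gives
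a meromorphic arc $c(s)$ along which $P_c$ is constant and $J$ is unbounded as
$s\to0$. We are free to make finite base changes and to apply meromorphic maps
$g(s)\in\GL_2$.

By the Hilbert--Mumford criterion, a pair $(a,b)$ is unstable for $\SL_2$ if
and only if there is a point $\xi$ with $\ord_\xi a\geq4$ and
$\ord_\xi b\geq5$. In particular the pairs of type $k$ are semistable. By
semistable reduction (see \cite{Mu2}, Lemma 5.3), we may assume that $c(s)$ is
holomorphic at $0$ and that $c(0)$ is semistable. We choose a sufficiently
general linear form $\ell$, so that $(c(s),\ell)\in\calU_k$ for small
$s\neq0$. Let $z(s)$ be the period. We shall find a flag $\varrho$ avoiding
$\Phi_0$ such that $\lambda_\varrho(z(s))$ tends to $0$ or $\infty$. This
function omits $0$ and $\infty$, so it is then not constant, and it belongs to
a component of $Y$ which was not discarded. Its values are roots of the fixed
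polynomial $P_c$, which is a contradiction.

\emph{Case 1: the form $\Delta$ of $c(0)$ is not zero.} We may assume that
$\ell$ does not divide it. By semistability, $(c(0),\ell)$ is regular. By (B)
we may assume that $z(s)$ is holomorphic at $0$. Let $\Phi\supset\Phi_0$ be the
set of roots of $T$ orthogonal to $z(0)$.

Suppose that $\Phi=\Phi_0$. By Lemma \ref{lem:inj}, the curve $C_{c(0)}$ is
smooth if $k=0$, and has a single singular point, of type $A_k$, if $k=1,2$. In
the latter case this point is the limit of the singular points of $C_{c(s)}$.
The orders of vanishing of $a$ and $b$ there can only increase in the limit,
and the type $A_k$ forces $\ord a=1$ if $k=1$ and $\ord b=2$ if $k=2$. So
$c(0)\in\calW_k$ in all cases. This is impossible, because $J$ is unbounded.

Hence $\Phi\neq\Phi_0$. For $r\in\Phi\setminus\Phi_0$ let $m(\bar r)$ be the
order of vanishing of $(r,z(s))$ at $s=0$. It is positive and finite. By Lemmas
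\ref{lem:inj} and \ref{lem:interior} and Corollary \ref{cor:lambda}, there is a
flag $\varrho$ avoiding $\Phi_0$ with
\[
\ord_{s=0}\lambda_\varrho(z(s))=\sum_{v\in\alpha}m(v)-\sum_{v\in\beta}m(v)\neq0 .
\]

\emph{Case 2: the form $\Delta$ of $c(0)$ is zero.} Then $c(0)=(-3f^2,2f^3)$
for a cubic form $f$. By semistability $f$ has three distinct zeros, and we may
assume that $\ell\nmid f$. After a base change, the monodromy is unipotent and
fixes every root of $\Phi_0$. By Lemma \ref{lem:typeII}, the image of $N$ spans
an isotropic plane. Let $I$ be its intersection with $T$. It is orthogonal to
$\ker N$, hence to $\Phi_0$. In the Baily--Borel compactification of any
arithmetic quotient of $\D$, the period $z(s)$ tends to a point of an open
boundary curve attached to $I$, by the nilpotent orbit theorem \cite{Sc}. For
the flag $\varrho$ of Lemma \ref{lem:cusp} we obtain
$\lambda_\varrho(z(s))\to0$ from Lemma \ref{lem:boundary}.
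\end{proof}

\section{Height bounds}
\label{sect:heights}

For a prime $\frakp$ of $K$, let $\calO_\frakp^\ur$ be the ring of integers of
the completed maximal unramified extension of $K_\frakp$.

\begin{definition}
Let $j\in J(\calW_k(\bar K))$ have coordinates in $K$. We say that $j$ has
\emph{good reduction} at $\frakp\nmid6$ if there is a pair $c$ with
coefficients in $\calO_\frakp^\ur$ such that $c$ and its reduction are both of
type $k$, and $J(c)=j$.
\end{definition}

\begin{theorem}
\label{thm:height}
If $j$ has good reduction at all $\frakp\notin S$ with $\frakp\nmid6$, then
$h(j)\leq(2D_KN_S)^\kappa$.
\end{theorem}

We need two standard tools. The first is the effective theorem on the unit
equation. If $L$ is a number field, $\Sigma$ a finite set of its primes, and
$u$ and $1-u$ are $\Sigma$-units, then
\begin{equation}
\label{eq:baker}
h(u)\leq(2D_LN_\Sigma)^{\kappa'},
\end{equation}
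where $\kappa'$ is effectively computable in terms of $[L:\Q]$. This follows
from \cite{GY}, Theorem 1, and the usual upper bound for the
$\Sigma$-regulator.

The second is a comparison of heights. Let $Z$ be a constructible subset of a
product of two projective spaces over $\bar\Q$, and assume that the first
projection has finite fibres on $Z$. Then
\begin{equation}
\label{eq:compare}
h(z_2)\ll h(z_1)+1,\qquad(z_1,z_2)\in Z(\bar\Q),
\end{equation}
with a constant which can be computed from $Z$. For we can stratify $Z$ so that
on each stratum the affine coordinates of $z_2$ satisfy monic equations whose
coefficients are regular functions of $z_1$.

\begin{proof}[Proof of Theorem \ref{thm:height}]
Let $K_0$ be a field of definition as in Lemma \ref{lem:descent}. There is an
integer $N_0$, divisible by $6$, with the following properties. Over
$\calO_{K_0}[1/N_0]$, the pairs $(c,\ell)$ with $c$ of type $k$, $\ell\neq0$
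and $\ell\nmid\Delta$ form a reduced locally closed subscheme of affine space,
the cover $Y$ extends to a finite \'etale cover of this scheme, and $\lambda$
and $1-\lambda$ extend to units. The field $K_0$, the integer $N_0$, and the
degree $n$ of the cover do not depend on $K$ or $S$. So we may assume that $K$
contains $K_0$ and that $S$ contains the primes dividing $N_0$.

By Proposition \ref{prop:indep}, the polynomial $P_j:=P_c$ is the same for all
$c$ with $J(c)=j$. Hence it has coefficients in $K$. Let $\frakp\notin S$, and
choose $c$ over $\calO_\frakp^\ur$ as in the definition of good reduction. The
reduction of $\Delta$ is not zero and the residue field is infinite. So there
is a linear form $\ell$ over $\calO_\frakp^\ur$ whose reduction is non-zero and
does not divide that of $\Delta$. Since $\calO_\frakp^\ur$ is strictly
henselian, all points of $Y$ above $(c,\ell)$ are defined over this ring.
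Therefore, for every root $u$ of $P_j$, both $u$ and $1-u$ are units of
$\calO_\frakp^\ur$.

It follows that the splitting field $L$ of $P_j$ is unramified over $K$ outside
$S$, and that $u$ and $1-u$ are units outside the set $\Sigma$ of primes above
$S$. As $[L:K]\leq n!$, the Dedekind--Hensel bound for the different gives
$D_LN_\Sigma\leq(2D_KN_S)^\kappa$. By \eqref{eq:baker}, the roots of $P_j$, and
hence its coefficients, have height at most $(2D_KN_S)^\kappa$ for a larger
$\kappa$. Finally, by Theorem \ref{thm:finite} we can apply \eqref{eq:compare}
to the set of all pairs $(P_c,J(c))$.
\end{proof}

\begin{remark}
Although $Y$ and $\lambda$ were constructed analytically, the number $\kappa$
can be computed. The proof uses only that $Y\to\calU_k$ is finite \'etale and
defined over a number field, that $\lambda$ and $1-\lambda$ are units on $Y$,
and that Proposition \ref{prop:indep} and Theorem \ref{thm:finite} hold. For a
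given candidate $(Y,\lambda)$ these properties can be decided by elimination.
We have shown that a suitable pair exists, so an enumeration of candidates
finds one. From it one computes $K_0$, $N_0$, $n$ and the constant in
\eqref{eq:compare}. This is done once for each $k$, independently of $K$
and $S$.
\end{remark}

\section{Curves and K3 surfaces with good reduction}

\subsection{Curves}
\label{sect:curves}

Let $\calO$ be a complete discrete valuation ring with fraction field $L$ of
characteristic $0$ and with algebraically closed residue field of
characteristic greater than $3$. Let $\calC$ be a smooth proper curve over
$\calO$ with geometrically connected fibres $C$ and $C_0$. We use Mumford's
theorem that, for a line bundle $\theta$ on $\calC$ with
$\theta^2\cong\omega_{\calC/\calO}$, the numbers $h^0(C,\theta)$ and
$h^0(C_0,\theta)$ have the same parity \cite{Mu1}. Its proof realizes
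$H^0(\theta)$ as the intersection of two maximal isotropic summands of a
quadratic module, and it is valid over any base on which $2$ is invertible.

\begin{proposition}
\label{prop:model}
If $C$ satisfies condition (i), respectively (ii), of Theorem
\ref{intro:curves}, then it is the normalization of $C_c$ for a pair $c$ over
$\calO$ such that $c$ and its reduction are both of type $0$, respectively of
type $2$. The value $J(c)$ depends only on the geometric isomorphism class
of $C$.
\end{proposition}

\begin{proof}
A curve of genus at least $5$ has at most one base point free pencil of degree
$3$. As $C$ has rational points, the trigonal line bundle is defined over $L$.
It extends to a line bundle $\calG$ on $\calC$. By semicontinuity and
Clifford's theorem, $h^0(C_0,\calG)=2$.

(i) We have $\calG^4\cong\omega_{\calC/\calO}$. Consider a fibre on which
$\calG$ has no base point, and let $f$ be the map to $\P^1$ which it defines.
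The trace splits the direct image of the structure sheaf as
$\calO_{\P^1}\oplus\calO_{\P^1}(-d)\oplus\calO_{\P^1}(-e)$ with $0<d\leq e$.
The splitting type of $f_*\omega$ is $(e-2,d-2,-2)$ by duality, and it is
$(4,4-d,4-e)$ by the projection formula. Hence $d=3$ and $e=6$. In particular
$h^0(C,\calG^2)=3$.

Suppose that $\calG$ has a base point $P$ on $C_0$. Then $C_0$ is
hyperelliptic, and $\calG|_{C_0}$ has class $H+P$, where $H$ is the
hyperelliptic class. From $4(H+P)\sim6H$ we obtain $4P\in|2H|$, so $P$ is a
Weierstrass point. Thus $\calG^2|_{C_0}$ has class $3H$, and
$h^0(C_0,\calG^2)=4$. This contradicts Mumford's theorem.

So $\calG$ defines a finite flat map $f:\calC\to\P^1_\calO$ of degree $3$. The
trace zero part $\calE$ of $f_*\calO_\calC$ has splitting type $(-3,-6)$ on
both fibres. Hence $H^0(\calE(3))$ is free of rank $1$, and a generator $y$ is
non-zero on both fibres. Its characteristic polynomial is $y^3+ay+b$, with
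forms $a,b$ over $\calO$ of degrees $6$ and $9$. On each fibre $y$ generates
the cubic extension of function fields. So the fibre maps birationally onto a
curve of arithmetic genus $7$, which must then be smooth. The only choices made
were the coordinates on $\P^1$ and the scaling of $y$. They do not change the
geometric $\GL_2$-orbit of $c$.

(ii) Let $P$ be the given point. The semigroup $\langle3,7\rangle$ is
symmetric, so $10P$ is a canonical divisor. Then $P$ is the unique effective
divisor of $\omega_C\otimes\calG^{-3}$. So it is defined over $L$ and extends to
a section, and $\calO_\calC(5P)$ is a square root of the canonical bundle. We
have $h^0(C,5P)=2$.

The semigroup of $P$ on $C_0$ contains $2$ or $3$. If it contained $2$, we
would have $h^0(C_0,5P)=3$, contradicting Mumford's theorem. So its least
positive element is $3$. It is symmetric because $10P$ is canonical. A
symmetric semigroup with least positive element $3$ has two generators, and
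since it has six gaps it is $\langle3,7\rangle$.

Hence $h^0(nP)$ is the same on both fibres for all $n$. We can choose functions
$x,y$ on $\calC\setminus P$ with poles of exact orders $3$ and $7$ on both
fibres. The coordinate ring of $\calC\setminus P$ is free over $\calO[x]$ with
basis $1,y,y^2$. Subtracting a polynomial in $x$ from $y$, we obtain the
equation $y^3+a(x)y+b(x)=0$, where $\deg a\leq4$ and $b$ has degree $7$ with a
unit as leading coefficient. Both fibres of this affine curve are smooth. Viewed
as forms of degrees $6$ and $9$, the polynomials $a,b$ thus give a pair of type
$2$ whose reduction is of type $2$. As before, its geometric orbit does not
depend on the choices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:curves}]
The construction in the proof of Proposition \ref{prop:model}, carried out over
$\bar K$, attaches a point $j=J(c)$ to $C$. It is Galois invariant, so its
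coordinates lie in $K$. By the proposition, $j$ has good reduction at all
$\frakp\notin S$ with $\frakp\nmid6$. So Theorem \ref{thm:height} bounds
$h(j)$. The theta null points of a fixed level of the Jacobian of $C$ are
related to $j$ by a constructible correspondence with finite fibres. By
\eqref{eq:compare}, their height is $O(h(j)+1)$. The effective comparison of
the theta height with the Faltings height (\cite{Pa}, Theorem 1.1) now gives
the bound for $h_F(C)$.
\end{proof}

\subsection{K3 surfaces}
\label{sect:K3}

Let $X$ be as in Theorem \ref{intro:K3}, with Weierstrass equation
$w^2=y^3+Ay+B$, where $A$ and $B$ are binary forms of degrees $8$ and $12$. Let
$\ell$ be a linear form which vanishes at the reducible fibre. For each of the
four fibre types we have
\[
A=\ell^2a,\qquad B=\ell^3b
\]
for a pair $c=(a,b)$. Since all other fibres are irreducible, $C_c$ is smooth
away from the zero of $\ell$. By \eqref{eq:table}, which holds in every
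characteristic other than $2$ and $3$, the pair $c$ is of type $0$ for $I_1^*$
and $IV^*$, of type $1$ for $III^*$, and of type $2$ for $II^*$. We put
$J(X)=J(c)$. It depends only on the geometric isomorphism class of the elliptic
surface. Conversely, $X$ is determined over $\bar K$ by $J(X)$ and the choice
of one of the at most $18$ zeros of $\Delta$.

\begin{proof}[Proof of Theorem \ref{intro:K3}]
Let $\frakp\notin S$, $\frakp\nmid6$, and choose a Weierstrass equation over
$\calO_\frakp^\ur$ whose reduction is of the same kind. The reducible fibre is
unique, so we can take $\ell$ to be a primitive form over $\calO_\frakp^\ur$.
Then $a$ and $b$ are integral by Gauss's lemma. The reduced surface has a
reducible fibre at the zero of the reduction of $\ell$, and by assumption this
is its only one. So the reduction of $c$ has the same type as $c$. Hence $J(X)$
has good reduction at $\frakp$, and Theorem \ref{thm:height} applies.
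\end{proof}

\end{document}
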